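\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bu}{\mathbf u}
\newcommand{\ex}{\mathbf e_x}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Traveling waves in a pressure-driven channel]{Traveling Waves with Prandtl--Batchelor Cat's Eyes in a Pressure-Driven Periodic Channel}
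\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Navier--Stokes equations in a periodic channel driven by a constant pressure gradient, with no-slip walls that are at rest or move in opposite directions. For walls at rest we prove that, for every period and every sufficiently small viscosity $\e^2$, there is a traveling wave different from plane Poiseuille flow. The same holds for every Couette--Poiseuille flow with an interior velocity maximum, at all wavenumbers above a threshold. The wave has amplitude $(a_*+o(1))\e^{2/3}$ with an explicit constant $a_*$. It carries two rows of cat's eyes of width $O(\e^{1/3})$, in which the rescaled vorticity tends to a constant. This justifies the nonlinear critical layer theory of Benney--Bergeron, Haberman and Smith--Bodonyi. It also shows that the laminar flow fails to attract some perturbations of size $O(\mathrm{Re}^{-1/6})$.

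The main difficulty is that the shear vanishes at interior levels where its vorticity gradient does not. We determine the vorticity there by a variational argument, couple it to the wall layers through a fixed point theorem, and obtain the amplitude from the exact balance of horizontal momentum.
\end{abstract}
\maketitle

\section{Introduction}

Steady Euler flows form an infinite-dimensional family, and few of them are approached by viscous flows. In the plane the basic constraint is the Prandtl--Batchelor principle \cite{P,B}: the limiting vorticity is constant where the streamlines are closed. Next to a moving wall, a periodic boundary layer fixes the constant \cite{W,DIN}. Viscous flows obeying these laws have been constructed in a disk \cite{FGLT1}, in an annulus \cite{FGLT2}, and in a strip \cite{FPZ}. Gui, Xie and Xu \cite{GXX} showed that the regular inviscid limits in a periodic strip are uniform, Couette or Poiseuille flows. Jia and Tao \cite{JT} treated a channel with counter-moving walls, where the limiting shear vanishes on an interior line. Their shear has constant vorticity, which keeps the linearized problem regular across that line.

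If the channel is also driven by a pressure gradient, the vorticity gradient is nonzero at an interior zero of the shear. The linearized Euler equation is then singular there, and a critical layer forms. This is the situation of a wave traveling on plane Poiseuille flow, seen from the frame of the wave. Benney and Bergeron \cite{BB} and Davis \cite{D} proposed that nonlinearity, rather than viscosity, can resolve the singularity. The streamlines then close into cat's eyes, to which the Prandtl--Batchelor principle applies. Haberman \cite{H} found the jump of the mean vorticity across such a layer. Smith and Bodonyi \cite{SB1,SB2} balanced the critical layer against the wall layer and predicted neutral waves of amplitude $\mathrm{Re}^{-1/3}$. These arguments are formal. Finite-amplitude waves in a channel have been computed since \cite{ZTSG}, and they are compared with the asymptotic theory in \cite{DW}.

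The rigorous constructions known to us rest on linear instability. Plane Poiseuille flow is unstable in a band of wavenumbers that tend to zero with the viscosity \cite{GGN}, and small waves bifurcate from the neutral curve \cite{JS,BGI}. At a fixed wavenumber and large Reynolds number the flow is linearly stable \cite{AH}, so no such bifurcation is available. Cat's eye solutions of the Euler equations near a shear flow are known \cite{LZ}, but they carry no information on viscous selection.

Here we construct the waves at a fixed period. To our knowledge, this is the first rigorous construction of Navier--Stokes waves with a nonlinear critical layer. It is also the first proof we know that plane Poiseuille flow fails to be globally attracting for every period and every sufficiently large Reynolds number.

\subsection{Mathematical formulation and main result}
Let $k>0$, $L=2\pi/k$, $\T=\R/L\mathbb Z$ and $\Omega=\T\times(-1,1)$. The walls $y=\pm1$ move with velocities $\pm\beta$, where $|\beta|<2$. The viscosity is $\e^2=\mathrm{Re}^{-1}$. In a frame moving with speed $c$ we consider
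\begin{equation}\label{NS}
\begin{cases}
\bu\cdot\nabla\bu+\nabla p-\e^2\Delta\bu=2\e^2\ex,\qquad \nabla\cdot\bu=0\quad\text{in }\Omega,\\[3pt]
\bu|_{y=\pm1}=(\pm\beta-c)\ex,
\end{cases}
\end{equation}
with $\bu$ and $p$ periodic in $x$. The field $\bu(x-ct,y)+c\ex$ then solves the time-dependent equations in the laboratory frame. The laminar solution of \eqref{NS} is $U_c(y)\ex$, where
\[
U_c=U_0-c,\qquad U_0(y)=1-y^2+\beta y .
\]
The case $\beta=0$ is plane Poiseuille flow. We write $\bu=(\psi_y,-\psi_x)$ and $\omega=\Delta\psi$, and we denote by $\av f$ the average of $f$ in $x$.

For $|\beta|<c<1+\beta^2/4$ the profile $U_c$ has two interior zeros,
\[
y_\pm=\tfrac\beta2\pm\rho,\qquad \rho=(1+\beta^2/4-c)^{1/2}.
\]
The wave is governed by the Rayleigh equation with a principal value,
\begin{equation}\label{Ray}
\varphi''-k^2\varphi=V_c\varphi,\qquad\varphi(\pm1)=0,\qquad V_c=\mathrm{p.v.}\frac{U_c''}{U_c}.
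\end{equation}
By Lemma \ref{spec} there is a number $k_\beta\ge0$, \emph{equal to zero when $\beta=0$}, with the following property. For every $k>k_\beta$ there is exactly one speed $c_*$ in the above range for which \eqref{Ray} has a positive solution $\varphi_*$. We normalize $\varphi_*$ in $L^2$. Put
\[
\Lambda(t)=\frac1{2\pi}\int_0^{2\pi}\sqrt{t-\cos\theta}\,d\theta,\qquad
C_0=\lim_{t\to\infty}\Big(2\sqrt t-\int_1^t\frac{dt'}{\Lambda(t')}\Big).
\]
The constant $C_0\approx1.95$ is, up to normalization, Haberman's constant; its positivity is shown in Lemma \ref{PB}. With $y_\pm$ and $\rho$ evaluated at $c_*$, define
\begin{equation}\label{astar}
C_1=2C_0\sum_\pm\sqrt{\frac{\varphi_*(y_\pm)}{\rho}},\qquad
C_2=\sum_\pm\varphi_*'(\pm1)^2\sqrt{\frac{k}{8(c_*\mp\beta)}},\qquad
a_*=\Big(\frac{C_1}{C_2}\Big)^{2/3}.
\end{equation}

\begin{theorem}\label{main}
Let $|\beta|<2$ and $k>k_\beta$. There are $\e_0,C>0$ such that, for every $\e\in(0,\e_0)$, the system \eqref{NS} has a smooth solution $(\bu^\e,p^\e)$ for some speed $c=c^\e$. As $\e\to0$, these solutions have the following properties.

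\smallskip\noindent
\textup{(i) Uniform velocity approximation:} $c^\e\to c_*$ and
\[
\|\bu^\e-(U_0-c^\e)\ex\|_{L^\infty(\Omega)}\le C\e^{1/3}.
\]

\noindent
\textup{(ii) Wave amplitude:} uniformly and in $H^1(\Omega)$,
\[
\e^{-2/3}\big(\psi^\e-\av{\psi^\e}\big)\longrightarrow a_*\varphi_*(y)\cos kx .
\]
In particular, $\bu^\e$ is not a parallel flow.

\smallskip\noindent
\textup{(iii) Vorticity in the critical layers:} the mean velocity $\av{\psi^\e_y}$ has exactly two zeros $y_\pm^\e$, and they converge to $y_\pm$. Let $\gamma_\pm=a_*\varphi_*(y_\pm)$ and $S_\pm=\rho\zeta^2\mp\gamma_\pm\cos kx$. Then, in $L^2_{\rm loc}(\T\times\R)$,
\[
\frac{\omega^\e(x,y_\pm^\e+\e^{1/3}\zeta)-\av{\omega^\e}(y_\pm^\e)}{\e^{1/3}}
\longrightarrow-\sgn\zeta\,\sqrt{\frac{\gamma_\pm}{\rho}}\int_1^{\max\{1,S_\pm/\gamma_\pm\}}\frac{dt}{\Lambda(t)} .
\]
The limit is constant in the cat's eye $\{S_\pm<\gamma_\pm\}$.
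\end{theorem}

\begin{remark}
The system \eqref{NS} with $c=c^\e$ is a steady problem with uniformly moving flat walls, and it has both the laminar solution and the wave. In the laboratory frame the wave starts within $C\,\mathrm{Re}^{-1/6}$ of the laminar flow in $L^\infty$ and never approaches it. Thus the transition threshold in $L^\infty$ or $L^2$ is at most $C\,\mathrm{Re}^{-1/6}$.
\end{remark}

\begin{remark}
Numerical and asymptotic studies find no linear instability at any Reynolds number once $|\beta|$ exceeds about $0.35$ \cite{Po,CS}. Theorem \ref{main} covers all $|\beta|<2$. It makes no claim about monotone profiles, including plane Couette flow, nor about the stability or uniqueness of the waves.
\end{remark}

\subsection{Main difficulties and ideas of the proof}
The flow has three scales: the channel width, the critical layer width $\e^{1/3}$, and the wall layer width $\e$. The formal critical layer solution is not smooth across the separatrices, so a high-order expansion would need further layers there and at the saddle points. We use only the leading profiles, which are those of the formal theory.

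\textbf{Step 1. The interior vorticity.} We freeze the velocity and solve the linear equation for the vorticity. The solution satisfies an orthogonality relation with all first integrals of the flow, of the kind used in the theory of enhanced diffusion \cite{FP}. This gives a sharp upper bound for its Dirichlet integral. A compactness--rigidity argument gives the matching lower bound. Together they identify the vorticity in the critical layers and produce the principal value in \eqref{Ray}. Arguing by compactness and using cutoffs that are constant on streamlines are ideas we take from \cite{JT}.

\textbf{Step 2. The wall layers.} Both walls move in the frame of the wave, and the wave is small. The wall layers are therefore perturbations of linear Stokes layers.

\textbf{Step 3. The amplitude.} We add two Lagrange multipliers to the Rayleigh equation and apply Schauder's theorem. The choice of $c$ removes one of them. The other is too small to be computed from our estimates. However, an exact identity shows that it vanishes when the mean wall stress balances the pressure gradient. At amplitude $a\e^{2/3}$, the critical layers contribute $C_1\sqrt a\,\e^{1/3}$ to this balance and the wall layers contribute $-C_2a^2\e^{1/3}$. This selects $a_*$.

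\subsection{Organization of the paper}
Section 2 constructs the leading profiles. Section 3 contains the estimates for the vorticity. Section 4 solves the nonlinear equations and proves Theorem \ref{main}. The Appendix treats the eigenvalue problem \eqref{Ray}.

Throughout,
\[
\delta=\e^{1/3},\qquad G=U_0''=-2,\qquad f_{\neq}=f-\av f,\qquad [f]=\av f(1)-\av f(-1).
\]
We write $f_n$ for the coefficient of $e^{inkx}$, and $\|\cdot\|$, $(\cdot,\cdot)$ for the norm and inner product of $L^2$. Constants are independent of $\e$, which is always taken small enough.

\section{Construction of the leading-order profiles}

\subsection{The Euler profile}
The distribution $V_c$ is the derivative of the $L^2$ function
\[
\Sigma_c(y)=\frac1\rho\log\Big|\frac{y-y_+}{y-y_-}\Big|.
\]
It acts on $H_0^1(-1,1)$ by $(V_c\varphi,\tilde\varphi)=-\int\Sigma_c(\varphi\tilde\varphi)'\,dy$. The next lemma is proved in the Appendix.

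\begin{lemma}\label{spec}
For $|\beta|<c<1+\beta^2/4$, the lowest Dirichlet eigenvalue of $-\partial_y^2+V_c$ is a simple negative eigenvalue $-k(c)^2$. Its normalized eigenfunction $\varphi_c$ is positive, depends continuously on $c$ in $H^1$, and satisfies $\varphi_c'(\pm1)\ne0$. The function $k(c)$ is continuous and strictly increasing, with range $(k_\beta,\infty)$. If $\beta=0$, then $k_\beta=0$.
\end{lemma}

We fix $k>k_\beta$, so that $k(c_*)=k$ and $\varphi_*=\varphi_{c_*}$. For $n\ne0$ let $\|\varphi\|_{1,n}^2=\|\varphi'\|^2+n^2k^2\|\varphi\|^2$ on $H_0^1(-1,1)$, and let $\|\cdot\|_{-1,n}$ be the dual norm. Let $\cZ\subset H_0^1(\Omega)$ and $\cY\subset H^{-1}(\Omega)$ be the spaces of real functions and distributions with zero $x$-average and finite norms
\[
\|\Phi\|_\cZ^2=\sum_{n\ne0}|n|\,\|\Phi_n\|_{1,n}^2,\qquad
\|f\|_\cY^2=\sum_{n\ne0}|n|\,\|f_n\|_{-1,n}^2 .
\]
Then $\Delta:\cZ\to\cY$ is an isomorphism. The inequality $\|\varphi\|_\infty\lesssim|n|^{-1/2}\|\varphi\|_{1,n}$ has three consequences.
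\begin{itemize}
\item The space $\cZ$ embeds compactly in $C(\bar\Omega)$.
\item For $f$ with zero $x$-average, $\|f\|_\cY\lesssim\|f\|_{L^1_yL^2_x}$.
\item If $V=\Sigma'$ with $\Sigma\in L^2(-1,1)$, then $\|V\varphi\|_{-1,n}\lesssim|n|^{-1/2}\|\Sigma\|\,\|\varphi\|_{1,n}$. Approximating $\Sigma$ by smooth functions, we find that
\begin{equation}\label{Vcomp}
V:\cZ\to\cY\ \text{ is compact, with norm at most }C\|\Sigma\|.
\end{equation}
\end{itemize}

We use the smooth potential $V_c^\e=GU_c/(U_c^2+\delta^2)$. Near $y_\pm$ it differs from $\frac{G}{2U_c'(y_\pm)}\partial_y\log(U_c^2+\delta^2)$ by a uniformly bounded function. Hence a primitive of $V_c^\e$ converges to $\Sigma_c$ in $L^2$, locally uniformly in $c$. Also $\|V_c^\e\|_{L^{5/2}}\lesssim\delta^{-3/5}$. Set
\[
e_1=\varphi_*\cos kx,\qquad e_2=\varphi_*\sin kx,\qquad J=[a_*/2,\,2a_*].
\]

\begin{lemma}\label{border}
There are a compact interval $I$ with $c_*$ in its interior and a constant $M_0$ with the following properties. For $c\in I$, $a\in J$ and $\|f\|_\cY\le1$, the system
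\begin{equation}\label{bord}
(\Delta-V_c^\e)\Phi=f+\mu_1e_1+\mu_2e_2,\qquad(\Phi,e_1)=a\|e_1\|^2,\qquad(\Phi,e_2)=0
\end{equation}
has a unique solution in $\cZ\times\R^2$, and $\|\Phi\|_\cZ+|\mu_1|+|\mu_2|\le M_0$. If $\e\to0$ and $\|f\|_\cY\to0$, then
\begin{equation}\label{mu1}
\mu_1=(k(c)^2-k^2)\,\vartheta+o(1),\qquad\text{with }\vartheta\ge a_*/4 .
\end{equation}
If in addition $c\to c_*$, then $\|\Phi-ae_1\|_\cZ\to0$.
\end{lemma}
\begin{proof}
By \eqref{Vcomp}, $\Delta-V_{c_*}$ is Fredholm of index zero. By Lemma \ref{spec}, its kernel is spanned by $e_1,e_2$. By symmetry, its range is the annihilator of $e_1,e_2$. So the system with potential $V_{c_*}$ is invertible, and for $f=0$ its solution is $(ae_1,0,0)$. By \eqref{Vcomp}, $V_c^\e\to V_{c_*}$ in operator norm as $(c,\e)\to(c_*,0)$. This gives everything except \eqref{mu1}.

Pairing \eqref{bord} with $\varphi_c\cos kx$ gives \eqref{mu1} with $\vartheta=(\Phi,\varphi_c\cos kx)/(e_1,\varphi_c\cos kx)$. This ratio equals $a$ when $c=c_*$, and it is at least $a_*/4$ after shrinking $I$.
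\end{proof}

\subsection{The Prandtl--Batchelor profile near a critical level}
Let $\rho>0$, and let $\gamma\in C(\T)$ have zero mean. On $\T\times\R$ put
\[
S=\rho\zeta^2+\gamma(x),\qquad s_0=\max\gamma,\qquad
\Gamma(s)=\int_\T2\sqrt{\rho(s-\gamma(x))}\,dx\quad(s\ge s_0).
\]
The cat's eye is the set $\{S<s_0\}$. Define
\[
W_\gamma=\sgn\zeta\int_{s_0}^{\max\{S,s_0\}}\frac{GL}{\Gamma(s)}\,ds,\qquad
\cI(\gamma)=\int_{\T\times\R}(\partial_\zeta W_\gamma-G)^2\,dx\,d\zeta .
\]
We also need a truncation $W_\gamma^\tau=\sgn\zeta\;h_\tau(S)$ for small $\tau>0$. Here $h_\tau$ is continuous and
\[
h_\tau=0\ \ (s\le s_0+\tau),\qquad h_\tau'=\frac{GL}{\Gamma}\ \ (s_0+\tau<s<1/\tau),\qquad h_\tau'=\frac{G}{2\sqrt{\rho s}}\ \ (s>1/\tau).
\]

\begin{lemma}\label{PB}
\textup{(a)} Let $W,\partial_\zeta W\in L^2_{\rm loc}(\T\times\R)$, and suppose that
\begin{equation}\label{limtr}
\int W\,\zeta\,(\partial_x\theta)(x,S)\,dx\,d\zeta=0\qquad\text{for all }\theta=\theta(x,s)\in C_c^\infty(\T\times\R).
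\end{equation}
Then $\int(\partial_\zeta W-G)^2\ge\cI(\gamma)$.

\textup{(b)} As $\tau\to0$, $W_\gamma^\tau\to W_\gamma$ locally uniformly and $\int(\partial_\zeta W^\tau_\gamma-G)^2\to\cI(\gamma)<\infty$.

\textup{(c)} If $\gamma=\pm\gamma_0\cos kx$ with $\gamma_0>0$, then $\cI(\gamma)=4LC_0\sqrt{\gamma_0/\rho}$. Moreover $C_0>0$.
\end{lemma}
\begin{proof}
For $\zeta>0$, write the odd part of $W$ as $h(x,S)$, and set $h(x,s)=0$ for $s\le\gamma(x)$. Since $ds=2\rho\zeta\,d\zeta$, the condition \eqref{limtr} says that $\partial_xh=0$ on $\T\times\R$. So $h=h(s)$. If $s<s_0$, then $\gamma>s$ on an open set, and therefore $h(s)=0$.

Replacing $W$ by its odd part does not increase $\int(\partial_\zeta W-G)^2$. For the odd part, the upper half of the eye has area $\Gamma(s_0)/(2\rho)$, and the integral equals
\begin{equation}\label{quad}
\frac{G^2\Gamma(s_0)}{\rho}+2\int_{s_0}^\infty\Big(\Gamma h'^2-2GLh'+\frac{G^2\Gamma'}{2\rho}\Big)ds .
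\end{equation}
The integrand is smallest when $h'=GL/\Gamma$. This proves (a).

The function $h_\tau$ differs from the optimal choice in two places. The set $\{s_0<S<s_0+\tau\}$ has area tending to zero. On $\{S>1/\tau\}$ we have $\partial_\zeta W^\tau_\gamma-G=O(\zeta^{-2})$. This proves (b).

By \eqref{quad},
\[
\cI(\gamma)=2G^2\lim_{s\to\infty}\Big(\frac{\Gamma(s)}{2\rho}-L^2\int_{s_0}^s\frac{ds'}{\Gamma(s')}\Big).
\]
In case (c), $\Gamma(s)=2L\sqrt{\rho\gamma_0}\,\Lambda(s/\gamma_0)$, which gives the formula. Since the eye has positive area, $\cI(\gamma)>0$.
\end{proof}

\subsection{The Prandtl profiles near the walls}
Near $y=\pm1$ we use the variable $\eta=(1\mp y)/\e$. The wall velocity is $-q_\pm$, where $q_\pm=c\mp\beta$ lies in a compact subset of $(0,\infty)$ for $c\in I$. For a small fixed $\kappa>0$, let $\cW$ be the space of functions on $\T\times(0,\infty)$ with finite norm
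\[
\|P\|_\cW=\big\|e^{\kappa\eta}(P,\,P_x,\,P_\eta,\,P_{\eta\eta},\,\e P_{x\eta},\,\e^2P_{xx})\big\|.
\]
The standard embedding $H^1_xL^2_\eta\cap L^2_xH^2_\eta\subset C_xH^1_\eta$ gives
\begin{equation}\label{trace}
\|e^{\kappa\eta}(P,P_\eta)\|_{L^\infty_xL^2_\eta}\lesssim\|P\|_\cW .
\end{equation}
For $q=q_\pm$ and a function $s(x)$ with zero mean, consider
\begin{equation}\label{wall}
-qP_x-P_{\eta\eta}-\e^2P_{xx}=F,\qquad
\int_0^\infty P_n'(\eta)\,e^{-\e|nk|\eta}\,d\eta=s_n\quad(n\ne0).
\end{equation}
The integral condition will express the no-slip condition.

\begin{lemma}\label{Stokes}
The problem \eqref{wall} has a unique solution in $\cW$. It satisfies $\av P'(0)=\int_0^\infty\av F\,d\eta$ and
\[
\|P\|_\cW\lesssim\|e^{\kappa\eta}F\|+\|s\|_{H^{3/4}}+\e^{3/2}\|s\|_{H^{3/2}},\qquad
\|\av P\|_\cW\lesssim\|e^{\kappa\eta}F\|.
\]
Suppose that $\e\to0$, $q\to q_*$, $\|e^{\kappa\eta}F\|\to0$, and that $s$ is bounded in $H^{3/2}$ and converges to $\hat s\cos kx$ in $H^1$. Then
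\begin{equation}\label{stream}
-\int_0^\infty\av{Ps_x}\,d\eta\longrightarrow\hat s^2\sqrt{\frac{k}{8q_*}} .
\end{equation}
\end{lemma}
\begin{proof}
The mean is $\av P=-\int_\eta^\infty(\eta'-\eta)\av F\,d\eta'$, which has the stated properties. Let $\xi=nk\ne0$ and $\lambda^2=\e^2\xi^2-iq\xi$ with $\operatorname{Re}\lambda>0$. Then
\[
\operatorname{Re}\lambda\ge|\lambda|/\sqrt2,\qquad|\lambda|^2\asymp|\xi|+\e^2\xi^2,\qquad|\lambda|\ge\e|\xi| .
\]
We choose $\kappa$ so that $2\kappa\le\operatorname{Re}\lambda$ for all $n\neq0$. The solutions in $\cW$ are
\[
P_n=Q+Be^{-\lambda\eta},\qquad Q=\frac1{2\lambda}\int_0^\infty e^{-\lambda|\eta-\eta'|}F_n(\eta')\,d\eta' .
\]
Young's inequality gives $\|e^{\kappa\eta}(\lambda^2Q,\lambda Q',Q'')\|\lesssim\|e^{\kappa\eta}F_n\|$. Moreover,
\[
\Big|\int_0^\infty Q'e^{-\e|\xi|\eta}d\eta\Big|\le|Q(0)|+(\e|\xi|)^{1/2}\|Q\|\lesssim|\lambda|^{-3/2}\|F_n\|.
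\]
The term $Be^{-\lambda\eta}$ contributes $-B\lambda/(\lambda+\e|\xi|)$ to the integral condition. Hence $B$ is uniquely determined, and $|\lambda|^{3/2}|B|\lesssim\|F_n\|+|\lambda|^{3/2}|s_n|$. Summing over $n$ proves the estimate.

In the limit, $P$ converges to the Stokes layer $-\hat s\operatorname{Re}e^{ikx-\lambda_*\eta}$, where $\lambda_*=\sqrt{q_*k}\,e^{-i\pi/4}$. The left side of \eqref{stream} tends to $\frac12\hat s^2\operatorname{Re}(ik/\bar\lambda_*)$, which is the right side.
\end{proof}

\section{Linear estimates for the vorticity equation}

\subsection{The vorticity equation}
Let $\cH$ be the space of $H^1(\Omega)$ functions that are constant on each wall, taken modulo constants, with norm $\|\nabla\theta\|$. For a Lipschitz stream function $\psi$ that is constant on each wall, put
\[
\mathfrak a(\omega,\theta)=\int_\Omega(\e^2\nabla\omega-\bu\,\omega)\cdot\nabla\theta .
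\]
Suppose that $\psi\in H^3$ satisfies the boundary conditions in \eqref{NS} and that $\omega=\Delta\psi$ satisfies
\begin{equation}\label{weak}
\mathfrak a(\omega,\theta)=\e^2G\int_\Omega\theta_y\qquad\text{for all }\theta\in\cH .
\end{equation}
Then $\bu\,\omega-\e^2\nabla\omega+\e^2G\mathbf e_y$ is divergence free and has no flux through horizontal circles. It is therefore the rotated gradient of a periodic function, which serves as the Bernoulli function $p+|\bu|^2/2$. So $\bu$ solves \eqref{NS}, and it is smooth by Stokes regularity.

In this subsection and the next two we regard $\psi$ as given. We assume that $\psi=\Psi(y)+\phi$, $U=\Psi'$, and that for some $c\in I$ and a fixed constant $M$,
\begin{equation}\label{class}
\|U-U_c\|_{W^{1,\infty}}\le M\delta^{1/4},\qquad\|\phi\|_\cZ\le M\delta^2,\qquad\|\nabla\phi\|_\infty\le M\delta^{21/20}.
\end{equation}
Constants may depend on $M$. The function $U$ has exactly two zeros $y^\e_\pm=y_\pm+O(\delta^{1/4})$. They divide $\Omega$ into three bands. We put $d(y)=\min_\pm|y-y_\pm^\e|$, so that $|U|\asymp d$. We also fix $d_0>0$ such that the collars $\cC_j=\{1-|y|<jd_0\}$, $j=1,2,3$, stay away from $y_\pm$ for all $c\in I$.

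Since $\mathfrak a(\theta,\theta)=\e^2\|\nabla\theta\|^2$ on $\cH$, the Lax--Milgram lemma gives a unique solution $\omega=Gy+w\in\cH$ of \eqref{weak}. Equivalently,
\begin{equation}\label{weak2}
\e^2\int\nabla w\cdot\nabla\theta+\int\theta\,\bu\cdot\nabla\omega=0\qquad\text{for all }\theta\in\cH .
\end{equation}

\begin{proposition}\label{interior}
Under \eqref{class},
\begin{equation}\label{wb}
[w]=\frac{\|\nabla w\|^2}{2L},\qquad\|\nabla w\|\lesssim\delta^{1/2},\qquad
\|\nabla w\|_{L^2(\cC_2)}\lesssim\delta^2,\qquad\|\av w'\|_{L^1}\lesssim\delta .
\end{equation}
Consider a sequence with $\e\to0$, $c\to c_\infty$ and $\delta^{-2}\phi\rightharpoonup\Phi$ in $\cZ$. Evaluate $y_\pm$ and $\rho$ at $c_\infty$, and put $\gamma^\pm=\mp\Phi(\cdot,y_\pm)$. Then
\begin{gather}
\delta^{-2}w_{\neq}\to V_{c_\infty}\Phi\quad\text{in }\cY,\label{lim1}\\
\delta^{-1}\|\nabla w\|^2\to\cI(\gamma^+)+\cI(\gamma^-),\label{lim2}\\
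W^\e_\pm:=\delta^{-1}\big(\omega(x,y_\pm^\e+\delta\zeta)-\av\omega(y_\pm^\e)\big)\to W_{\gamma^\pm}\quad\text{in }L^2_{\rm loc}(\T\times\R).\label{lim3}
\end{gather}
\end{proposition}

We begin with two identities. Taking $\theta=\omega$ in \eqref{weak2} gives $\int\nabla w\cdot\nabla\omega=0$. This is the first formula in \eqref{wb}, and it implies $\|\nabla w\|\lesssim1$. Next let $H\in\cH$ be a first integral, that is, $\bu\cdot\nabla H=0$. Taking $\theta=H$ gives $\int\nabla w\cdot\nabla H=0$. Since $H-Gy=w-(\omega-H)$, we obtain
\begin{equation}\label{Pyth}
\|\nabla(H-Gy)\|^2=\|\nabla w\|^2+\|\nabla(\omega-H)\|^2 .
\end{equation}

\subsubsection{Estimates along the streamlines}
Let $K$ be a large constant depending on $M$; we enlarge it finitely many times. For $d(y)\ge K\delta$, the equation $\Psi(z)=\psi(x,y)$ has a unique solution $z=z(x,y)$ in the same band as $y$. We have $\nabla z=\nabla\psi/U(z)$, and $U$ is Lipschitz. Hence
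\begin{equation}\label{z}
z-y=\frac\phi U+O\Big(\frac{\delta^4}{d^3}\Big)=O\Big(\frac{\delta^2}d\Big),\qquad
|\nabla(z-y)|\lesssim\frac{\delta^2}{d^2}+\frac{|\nabla\phi|}{d}.
\end{equation}
By \eqref{class}, $(x,y)\mapsto(x,z)$ is uniformly bi-Lipschitz there, and $z=y$ on the walls. In these coordinates,
\begin{equation}\label{zt}
\int\theta\,\bu\cdot\nabla\omega\,dx\,dy=\int U(z)\,\theta\,\partial_x\omega\,dx\,dz .
\end{equation}
We write $\bar f(z)$ for the $x$-average at fixed $z$, and put $\omega^\sharp=\omega-\bar\omega(z)$. This function vanishes on the walls.

\begin{lemma}\label{homog}
\textup{(a)} $\|\omega^\sharp\|_{L^2(d\ge K\delta)}\lesssim\delta^{5/2}$.

\textup{(b)} Let $\sigma(z)$ be Lipschitz and supported in $\{d(z)\ge K\delta\}$. Then
\[
\|\sigma\nabla w\|\lesssim\|\sigma\nabla(z-y)\|+\delta^{5/2}\|\sigma'\|_\infty .
\]

\textup{(c)} Let $H\in\cH$ be a function of $z$ on $\{d\ge K\delta\}$, and let $r=\omega-H$. Then, for each fixed $R$,
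\[
\|r_{\neq}\|_{L^1_yL^2_x}\lesssim\delta^{3/2}\|\nabla r\|+\delta^{5/2},\qquad
\sup_{d\le R\delta}\|r_{\neq}\|_{L^2_x}\le C_R\big(\delta^{1/2}\|\nabla r\|+\delta^{3/2}\big).
\]
\end{lemma}
\begin{proof}
(a) Let $\sigma(z)$ vanish for $d\le K\delta$ and equal one for $d\ge(K+1)\delta$, with $|\sigma'|\lesssim\delta^{-1}$. Take $\theta=\sigma^2U(z)^{-1}\partial_x^{-1}\omega^\sharp$ in \eqref{weak2}, where the primitive has zero mean at fixed $z$. By \eqref{zt} and $\|\nabla\omega\|+\|\nabla w\|\lesssim1$,
\[
\|\sigma\omega^\sharp\|^2\lesssim\e^2\|\nabla\theta\|\lesssim\delta^6\big(\delta^{-1}+\delta^{-2}\|\sigma\omega^\sharp\|\big).
\]
This gives (a) after enlarging $K$.

(b) Put $r=\omega-Gz=\bar r(z)+\omega^\sharp$. Take $\theta=\sigma^2\omega^\sharp+m(z)$, where $m'=\sigma^2\bar r'$ and $m$ is continued by constants across the critical layers. Then $\theta\in\cH$, the integral \eqref{zt} vanishes, and
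\[
\nabla\theta=\sigma^2\nabla r+2\sigma\sigma'\omega^\sharp\nabla z .
\]
So \eqref{weak2} reads $\int(\nabla r+G\nabla(z-y))\cdot\nabla\theta=0$. The Cauchy--Schwarz inequality and (a) give (b).

(c) On $\{d\ge K\delta\}$ we have $r=\bar r(z)+\omega^\sharp$ and $\|\bar r'\|\lesssim\|\nabla r\|$. Let $\mathsf M$ be the Hardy--Littlewood maximal operator. By \eqref{z},
\[
|\bar r(z)-\bar r(y)|\lesssim\delta^2d^{-1}\,\mathsf M\bar r'(y)\qquad(d\ge2K\delta).
\]
The function $\bar r(y)$ does not contribute to $r_{\neq}$. Therefore
\[
\int_{d\ge2K\delta}\|r_{\neq}\|_{L^2_x}\,dy\lesssim\delta^{3/2}\|\nabla r\|+\delta^{5/2}.
\]
For $d\le R\delta$, we compare $r_{\neq}(\cdot,y)$ with its average over an adjacent interval on which $2K\delta<d<3K\delta$. The difference is at most $C_R\delta^{1/2}\|r_y\|$ in $L^2_x$. This proves the second estimate, and with $R=2K$ it completes the first.
\end{proof}

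\subsubsection{Compactness and rigidity in the critical layers}

\begin{proof}[Proof of Proposition \ref{interior}]
Take a sequence as in the statement. Then $\delta^{-2}\phi\to\Phi$ uniformly. Near $y^\e_\pm$ put $\zeta=(y-y_\pm^\e)/\delta$ and $S^\e=\mp\delta^{-2}(\psi-\Psi(y_\pm^\e))$. By \eqref{class},
\begin{equation}\label{Sconv}
S^\e\to S=\rho\zeta^2+\gamma^\pm(x),\qquad\partial_\zeta S^\e\to2\rho\zeta,\qquad\text{locally uniformly.}
\end{equation}
Write $\cI=\cI(\gamma^+)+\cI(\gamma^-)$.

\emph{Step 1: the upper bound.} Fix a small $\tau$. We define a first integral $H$. In each of the two layers $\{S^\e\le1/\tau\}$ let
\[
H=\delta\,\sgn\zeta\;h_\tau(S^\e)+\text{const},
\]
with $h_\tau$ built from $\gamma^\pm$. There is no jump at $\zeta=0$, because $S^\e<s_0+\tau$ there. In each of the three remaining regions let $H=Gz+\text{const}$. The regions meet along streamlines, so the constants can be chosen to make $H$ continuous. Then $H\in\cH$ and $\bu\cdot\nabla H=0$.

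Let $R$ be large, depending on $\tau$. On $\{|\zeta|\le R\}$, by \eqref{Sconv}, $\delta^{-1}(H-H|_{\zeta=0})\to W^\tau_{\gamma^\pm}$ uniformly, and $H_y\to\partial_\zeta W^\tau_{\gamma^\pm}$ boundedly almost everywhere. On the same set $|H_x|\lesssim_\tau|\phi_x|/\delta$, so its squared $L^2$ norm there is $O_\tau(\delta^2)$. On $\{d\ge R\delta\}$, \eqref{z} gives
\[
\int_{d\ge R\delta}|\nabla(H-Gy)|^2\lesssim\delta R^{-3}+\delta^2 .
\]
Letting $\e\to0$ and then $R\to\infty$, we find
\begin{equation}\label{upper}
\delta^{-1}\|\nabla(H-Gy)\|^2\to\cI_\tau:=\sum_\pm\int(\partial_\zeta W^\tau_{\gamma^\pm}-G)^2 .
\end{equation}
By Lemma \ref{PB}(b), $\cI_\tau\to\cI$ as $\tau\to0$. So \eqref{Pyth} gives $\limsup\delta^{-1}\|\nabla w\|^2\le\cI$.

\emph{Step 2: the lower bound.} Put $r=\omega-H$. By \eqref{Pyth} and \eqref{upper}, $\|\nabla r\|\lesssim\delta^{1/2}$. Lemma \ref{homog}(c) bounds $r_{\neq}$, and $\|r_y\|$ bounds the variation of $\av r$. Hence $W^\e_\pm$ and $\partial_\zeta W^\e_\pm$ are bounded in $L^2_{\rm loc}$. Let $W_\pm$ be a weak limit along a subsequence.

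For $\theta\in C_c^\infty(\T\times\R)$, we test \eqref{weak2} with $\theta(x,S^\e)$ in one layer, extended by zero. Its gradient is $O(\delta^{-1/2})$ in $L^2$. Since $\bu\cdot\nabla S^\e=0$, an integration by parts gives
\[
\delta^3\Big|\int W^\e_\pm\,\partial_\zeta S^\e\,(\partial_x\theta)(x,S^\e)\,dx\,d\zeta\Big|\lesssim\e^2\delta^{-1/2}=\delta^{11/2}.
\]
By \eqref{Sconv}, $W_\pm$ satisfies \eqref{limtr}. We have $w_y=\partial_\zeta W^\e_\pm-G$. Lower semicontinuity and Lemma \ref{PB}(a) now give $\liminf\delta^{-1}\|\nabla w\|^2\ge\cI$. This proves \eqref{lim2}.

It follows from \eqref{Pyth} that $\delta^{-1}\|\nabla r\|^2\to\cI_\tau-\cI$. The constants in Lemma \ref{homog}(c) do not depend on $\tau$. Therefore
\begin{equation}\label{rsmall}
\limsup\delta^{-2}\|r_{\neq}\|_\cY\lesssim(\cI_\tau-\cI)^{1/2},
\end{equation}
and $\limsup\|W^\e_\pm-W^\tau_{\gamma^\pm}\|_{L^2(|\zeta|<R)}\le C_R(\cI_\tau-\cI)^{1/2}$. Letting $\tau\to0$ proves \eqref{lim3}.

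\emph{Step 3: the principal value.} We have $w_{\neq}=r_{\neq}+H_{\neq}$. By \eqref{rsmall}, it remains to show that $\delta^{-2}H_{\neq}\to V_{c_\infty}\Phi$ in $\cY$ for fixed $\tau$.

On $\{d\le R\delta\}$, the function $\delta^{-2}H_{\neq}$ equals $\delta^{-1}(W^\tau_{\gamma^\pm})_{\neq}(x,\zeta)$ up to $o(1)$ in $L^1_yL^\infty_x$. This profile is odd in $\zeta$. Each of its Fourier coefficients, restricted to $|\zeta|\le R$, is therefore the $y$-derivative of a bounded function supported in an interval of length $O(\delta)$, and it tends to zero in $H^{-1}$. The $L^1_y$ norms of these coefficients are square summable and independent of $\e$. By dominated convergence in $n$, this part tends to zero in $\cY$.

On $\{d>R\delta\}$, \eqref{z} gives $\delta^{-2}H_{\neq}=V^R\delta^{-2}\phi$ up to $O(R^{-2})$ in $L^1_yL^\infty_x$, where $V^R=G\,1_{d>R\delta}/U$. Let $\tilde U=(y_+^\e-y)(y-y_-^\e)$. By \eqref{class}, $|U-\tilde U|\lesssim\delta^{1/4}d$. So replacing $U$ by $\tilde U$ changes $V^R$ by $O(\delta^{1/4}|\log\delta|)$ in $L^1$. Partial fractions then show that a primitive of $V^R$ is, up to a uniform $o(1)$,
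\[
\frac{2}{y_+^\e-y_-^\e}\log\frac{\max\{|y-y_+^\e|,R\delta\}}{\max\{|y-y_-^\e|,R\delta\}} .
\]
This converges to $\Sigma_{c_\infty}$ in $L^2$. By \eqref{Vcomp}, $V^R\delta^{-2}\phi\to V_{c_\infty}\Phi$ in $\cY$. Letting $R\to\infty$ and then $\tau\to0$ proves \eqref{lim1}.

\emph{Step 4: the uniform bounds.} Every sequence satisfying \eqref{class} with $\e\to0$ has a subsequence of the above kind. Hence \eqref{lim2} implies $\|\nabla w\|\lesssim\delta^{1/2}$. Apply Lemma \ref{homog}(b) and \eqref{z} with a fixed cutoff $\sigma$ supported in $\cC_3$ and equal to one near $\overline{\cC_2}$. This gives $\|\nabla w\|_{L^2(\cC_2)}\lesssim\delta^2$. The choice $\sigma=(d(z)-K\delta)_+$ gives $\|d\,\nabla w\|_{L^2(d\ge3K\delta)}\lesssim\delta^{3/2}$. By the Cauchy--Schwarz inequality on $\{d\ge3K\delta\}$ and on its complement, $\|\av w'\|_{L^1}\lesssim\delta$.
\end{proof}

\subsection{Wall estimates}
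Let $\ell=(\log\e)^2$. We call a quantity \emph{negligible} if it is $O(\e^N)$ for every $N$; an example is $e^{-\kappa\ell/2}$. Fix a smooth function $\chi_0$ equal to one on $[0,\frac12]$ and zero on $[1,\infty)$. Put $\chi=\chi_0(\eta/\ell)$ and $\tilde\chi=\chi_0(\eta/2\ell)$. Given $P^\pm\in\cW$ with $\|P^\pm\|_\cW\le\ell$, define
\begin{equation}\label{gdef}
g=\delta^2\sum_\pm(\chi P^\pm)\Big(x,\frac{1\mp y}\e\Big),\qquad\omega^W=g_y,\qquad
\Delta\phi^W=\omega^W_{\neq},\quad\phi^W|_{y=\pm1}=0 .
\end{equation}
Let $\sigma^\pm(x)$ have zero mean and Fourier coefficients
\begin{equation}\label{sigma}
\sigma_n^\pm=\delta^{-2}\partial_y\phi^W_n(\pm1)+\int_0^\infty(P_n^\pm)'\,e^{-\e|nk|\eta}\,d\eta .
\end{equation}

\begin{lemma}\label{phiW}
We have $\|\sigma^\pm\|_{H^{3/2}}\lesssim\e\ell$ and
\[
\|\nabla\phi^W\|+\|\nabla\phi^W_x\|\lesssim\delta^2\e^{1/2}\ell,\qquad
\|\nabla^2\phi^W\|_{L^\infty_xL^2_y}\lesssim\delta^2\e^{-1/2}\ell,\qquad
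\|\nabla\phi^W\|_\infty\lesssim\delta^2\ell .
\]
In particular, $\|\phi^W\|_\cZ=o(\delta^2)$.
\end{lemma}
\begin{proof}
The energy estimate gives $\|\nabla\partial_x^j\phi^W\|\le\|\partial_x^jg\|$. This is $O(\delta^2\e^{1/2}\ell)$ for $j=0,1$, and $O(\delta^2\e^{-3/2}\ell)$ for $j=2$. Interpolation in $x$ gives
\[
\|\nabla\phi^W\|_{L^\infty_xL^2_y}\lesssim\delta^2\e^{1/2}\ell,\qquad\|\nabla\phi^W_x\|_{L^\infty_xL^2_y}\lesssim\delta^2\e^{-1/2}\ell .
\]
By \eqref{trace}, $\phi^W_{yy}=\omega^W_{\neq}-\phi^W_{xx}$ obeys the second bound as well. Interpolation in $y$ gives the uniform bound.

Let $\xi=|nk|$. Green's formula gives
\[
\partial_y\phi_n^W(-1)=-\int_{-1}^1\omega_n^W\,\frac{\sinh\xi(1-y)}{\sinh2\xi}\,dy .
\]
In the lower layer the kernel is $e^{-\e\xi\eta}+O(\e\eta e^{-\xi})$. In the upper layer it is $O(\e\eta e^{-\xi})$. Removing the cutoff $\chi$ costs $O(\ell e^{-\kappa\ell/2}e^{-\e\xi\ell/2})$. So
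\[
|\sigma_n^-|\lesssim\e\ell e^{-\xi}+\ell e^{-\kappa\ell/2}e^{-\e\xi\ell/2},
\]
which gives the claim. The upper wall is symmetric.
\end{proof}

Now let $\psi=\Psi+\delta^2\Phi+\phi^W$, where
\[
U(\pm1)=-q_\pm,\qquad|U'|\lesssim1,\qquad\Phi|_{y=\pm1}=0,\qquad\|\Phi\|_{H^3(\cC_1)}\le\ell .
\]
Near $y=\pm1$ put $b=\psi_y+q_\pm$ and $v=-\int_0^\eta b_x\,d\eta'$. Thus $\e v$ is the velocity in the direction of increasing $\eta$. Define
\begin{equation}\label{F}
F^\pm=\int_\eta^\infty\partial_x(\tilde\chi\,b\,P^\pm_\eta)\,d\eta'-\tilde\chi\,v\,P^\pm_\eta .
\end{equation}
Suppose that $P^\pm$ solves \eqref{wall} with this right side. Differentiating in $\eta$, we see that $\varpi^\pm=\delta^2\partial_yP^\pm$ satisfies
\begin{equation}\label{varpi}
\bu\cdot\nabla\varpi^\pm-\e^2\Delta\varpi^\pm=0\qquad\text{for }0<\eta<\ell .
\end{equation}

\begin{lemma}\label{Fest}
We have $\|e^{\kappa\eta}F^\pm\|\lesssim\delta^2\ell^3$.
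\end{lemma}
\begin{proof}
We claim that, on $0<\eta<2\ell$,
\[
\|b\|_\infty+\|b_x\|_{L^2_{x,\eta}}+\|b_\eta\|_{L^\infty_xL^2_\eta}\lesssim\delta^2\ell^{3/2}.
\]
The term $U+q_\pm$ contributes $O(\e\ell)$. The term $\delta^2\Phi_y$ is handled by the bound for $\nabla^2\Phi$ in $L^\infty_yL^2_x\cap L^\infty_xL^2_y$, which follows from the $H^3$ bound. The term $\phi^W_y$ is covered by Lemma \ref{phiW}. This proves the claim, and it implies $\|v\|_{L^2_xL^\infty_\eta}\lesssim\delta^2\ell^2$.

With $B=\tilde\chi b$ and $P=P^\pm$, an integration by parts gives
\[
F^\pm=\int_\eta^\infty(B_xP_\eta-B_\eta P_x)\,d\eta'-BP_x-\tilde\chi vP_\eta .
\]
All terms are supported in $\eta\le2\ell$. After multiplication by $e^{\kappa\eta}$, the integral is at most
\[
\|B_x\|_{L^2_\eta}\|e^{\kappa\eta}P_\eta\|_{L^2_\eta}+\|B_\eta\|_{L^2_\eta}\|e^{\kappa\eta}P_x\|_{L^2_\eta}.
\]
Taking $L^2$ norms and using \eqref{trace} proves the lemma.
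\end{proof}

\section{Existence for the nonlinear equations}

\subsection{The fixed point problem}
Let $\cK$ be the set of tuples $(\Phi,m,P^+,P^-,c,a)$ such that $c\in I$, $a\in J$, $m\in H^1(-1,1)$ has zero mean, and
\begin{gather*}
\|\Phi\|_\cZ\le M_0,\qquad\|\Phi\|_{W^{2,5/2}(\Omega)}\le\delta^{-19/20},\qquad\|\Phi\|_{H^3(\cC_1)}\le\ell,\\
\|m'\|\le\delta^{1/4},\qquad\|P^\pm\|_\cW\le\ell,\qquad\|\av{P^\pm}\|_\cW\le\delta^{3/2}.
\end{gather*}
To such a tuple we associate $g,\omega^W,\phi^W$ by \eqref{gdef}. We put
\begin{equation}\label{ansatz}
\psi=\Psi+\phi,\qquad\phi=\delta^2\Phi+\phi^W,\qquad\Psi'=U=U_c+U_1,
\end{equation}
where $U_1''=m'+\av g''$ and $U_1(\pm1)=0$. We have $|\av g'|\lesssim\delta^2\e^{-1}\delta^{3/2}=\delta^{1/2}$. Together with Lemma \ref{phiW} and the embedding $W^{2,5/2}\subset C^1$, this shows that \eqref{class} holds with a fixed $M$.

The cutoff in $\omega^W$ produces an error, which we record as a functional on $\cH$:
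\[
\mathcal G(\theta)=\mathfrak a(\omega^W,\theta)-\sum_\pm\mathfrak a\big(\varpi^\pm,\chi\,(\theta-\theta|_{y=\pm1})\big).
\]
The integrands cancel for $\eta<\ell/2$. By the exponential weight in $\cW$, the norm of $\mathcal G$ is negligible.

We define a new tuple, marked by tildes, in four steps.
\begin{enumerate}
\item Let $w\in\cH$ solve
\[
\mathfrak a(Gy+w,\theta)=\e^2G\int\theta_y-\mathcal G(\theta)\qquad(\theta\in\cH).
\]
It differs from the function in Proposition \ref{interior} by a term that is negligible in $\cH$. Let $\tilde m=\av w$, normalized to have zero mean.
\item Let $(\tilde\Phi,\mu_1,\mu_2)$ solve \eqref{bord} with $f=\delta^{-2}w_{\neq}-V_c^\e\Phi$.
\item Let $\tilde P^\pm$ solve \eqref{wall} with $q=q_\pm$, with $F^\pm$ from \eqref{F}, and with $s^\pm=\tilde\Phi_y(\cdot,\pm1)+\sigma^\pm$.
\item Let $\tilde c$ be the point of $I$ nearest to $c-\mu_1$. Let $\tilde a$ be the point of $J$ nearest to $a+\mathfrak m$, where
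\[
\mathfrak m=\delta^{-1}[w]-\delta^{-2}\sum_\pm\av{\tilde P^\pm}'(0).
\]
\end{enumerate}
The last step is the usual device for a Poincar\'e--Miranda argument.

\begin{proposition}\label{fixed}
For small $\e$, this map is well defined on $\cK$ and has a fixed point. Uniformly on $\cK$,
\begin{equation}\label{out}
\|f\|_\cY\to0,\qquad\|\tilde\Phi\|_{H^3(\cC_1)}+\|\tilde P^\pm\|_\cW\lesssim1 .
\end{equation}
\end{proposition}
\begin{proof}
Take any sequence of tuples with $\e\to0$. Along a subsequence, $c\to c_\infty$ and $\Phi\rightharpoonup\Phi_\infty$ in $\cZ$. By Lemma \ref{phiW}, also $\delta^{-2}\phi\rightharpoonup\Phi_\infty$. By \eqref{lim1} and \eqref{Vcomp}, both terms of $f$ converge to $V_{c_\infty}\Phi_\infty$. So $\|f\|_\cY\to0$ uniformly on $\cK$, and Lemma \ref{border} gives $\|\tilde\Phi\|_\cZ\le M_0$.

It follows that $\|w_{\neq}\|_{H^{-1}}\lesssim\delta^2$. By \eqref{wb}, $\|w_{\neq}\|_{H_0^1}\lesssim\delta^{1/2}$. Hence $\|w_{\neq}\|\lesssim\delta^{5/4}$, and the Gagliardo--Nirenberg inequality gives
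\[
\|w_{\neq}\|_{L^{5/2}}\lesssim\|w_{\neq}\|^{4/5}\|\nabla w_{\neq}\|^{1/5}\lesssim\delta^{11/10}.
\]
The equation for $\tilde\Phi$ is
\begin{equation}\label{Poisson}
\Delta\tilde\Phi=\delta^{-2}w_{\neq}+V_c^\e(\tilde\Phi-\Phi)+\mu_1e_1+\mu_2e_2 .
\end{equation}
Its right side is $O(\delta^{-9/10})$ in $L^{5/2}(\Omega)$. By \eqref{wb}, it is $O(1)$ in $H^1(\cC_2)$. Elliptic regularity gives $\|\tilde\Phi\|_{W^{2,5/2}}\lesssim\delta^{-9/10}$ and $\|\tilde\Phi\|_{H^3(\cC_1)}\lesssim1$.

Thus $\|s^\pm\|_{H^{3/2}}\lesssim1$. Lemmas \ref{Stokes} and \ref{Fest} give $\|\tilde P^\pm\|_\cW\lesssim1$ and $\|\av{\tilde P^\pm}\|_\cW\lesssim\delta^2\ell^3$. Finally $\|\tilde m'\|\lesssim\delta^{1/2}$. So the map sends $\cK$ into itself.

Now fix $\e$. The set $\cK$ is a nonempty closed bounded convex subset of a separable reflexive space. If a sequence of tuples converges weakly, then $\bu$ converges uniformly, by compact embeddings. Hence $\mathcal G$ and $w$ converge weakly, and $F^\pm$ converges in distributions. The remaining steps are linear problems whose coefficients depend continuously on $c$. Therefore the new tuples converge weakly. The Schauder--Tychonoff theorem, in the weak topology, gives a fixed point.
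\end{proof}

\subsection{Proof of Theorem \ref{main}}
For each small $\e$ take a fixed point, and put $\omega=Gy+w+\omega^W$.

\emph{Step 1: the equations at a fixed point.} By \eqref{varpi}, the sum in the definition of $\mathcal G$ vanishes. Thus $\mathfrak a(\omega^W,\theta)=\mathcal G(\theta)$, and $\omega$ satisfies \eqref{weak}. By \eqref{ansatz} and \eqref{Poisson}, after adjusting the additive constant in $w$,
\begin{equation}\label{defect}
\Delta\psi=\omega+\delta^2(\mu_1e_1+\mu_2e_2).
\end{equation}
The integral condition in \eqref{wall} and the definition \eqref{sigma} give $\phi_y=0$ on both walls. Since $U(\pm1)=\pm\beta-c$, the boundary conditions in \eqref{NS} hold. Also
\begin{equation}\label{jump}
[\omega]=2G+\delta\,\mathfrak m .
\end{equation}
It remains to show that $\mu_1=\mu_2=0$.

\emph{Step 2: the speed.} If $c$ were the right endpoint of $I$, then $\tilde c=c$ would force $\mu_1\le0$. But \eqref{mu1} and the strict monotonicity of $k(c)$ give $\mu_1>0$ there for small $\e$. The left endpoint is excluded in the same way. So $c$ is an interior point and $\mu_1=0$. By \eqref{mu1} and Lemma \ref{border},
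\begin{equation}\label{conv}
c\to c_*,\qquad\|\Phi-ae_1\|_\cZ\to0 .
\end{equation}

\emph{Step 3: the amplitude.} We claim that
\begin{equation}\label{balance}
\mathfrak m=C_1\sqrt a-C_2a^2+o(1).
\end{equation}
We may assume that $a$ converges. By \eqref{wb}, \eqref{lim2}, \eqref{conv} and Lemma \ref{PB}(c), we have $\delta^{-1}[w]=C_1\sqrt a+o(1)$.

For the wall terms, Lemma \ref{Stokes} and \eqref{F} give $\av{P^\pm}'(0)=-\int_0^\infty\av{\tilde\chi vP^\pm_\eta}\,d\eta$. Since $v|_{\eta=0}=0$ and $v_\eta=-\phi_{xy}$, an integration by parts yields, up to negligible terms,
\[
\sum_\pm\av{P^\pm}'(0)=-\sum_\pm\int_0^\infty\av{\chi P^\pm(\delta^2\Phi_{xy}+\phi^W_{xy})}\,d\eta .
\]
The contribution of $\phi^W$ is a multiple of
\[
\int_\Omega g\,\phi^W_{xy}=-\int_\Omega\omega^W\phi^W_x=-\int_\Omega\Delta\phi^W\,\phi^W_x=0 .
\]
By \eqref{out} and Lemma \ref{phiW}, $\Phi_{xy}=s^\pm_x+o(1)$ in $L^2_x$, uniformly for $\eta\le\ell$. By \eqref{out}, \eqref{conv} and interpolation, $s^\pm-a\varphi_*'(\pm1)\cos kx\to0$ in $H^1(\T)$. So \eqref{stream} gives $\delta^{-2}\sum_\pm\av{P^\pm}'(0)=C_2a^2+o(1)$. This proves \eqref{balance}.

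The function $C_1\sqrt a-C_2a^2$ is positive on $[a_*/2,a_*)$ and negative on $(a_*,2a_*]$. As in Step 2, $a$ cannot be an endpoint of $J$. Hence $\mathfrak m=0$ and $a\to a_*$.

\emph{Step 4: the momentum identity.} Take $\theta=y$ in \eqref{weak}. By \eqref{jump},
\[
-\int_\Omega\psi_x\,\omega=\e^2L([\omega]-2G)=0 .
\]
Also $\int_\Omega\psi_x\Delta\psi=0$, because $\psi_x$ vanishes on the walls. Then \eqref{defect} and $\mu_1=0$ give $\mu_2(\psi_x,e_2)=0$. But
\[
(\psi_x,e_2)=-k(\phi,e_1)=-k\delta^2\big(a\|e_1\|^2+o(1)\big)\ne0 .
\]
Therefore $\mu_2=0$ and $\Delta\psi=\omega$. By the discussion after \eqref{weak}, $\bu$ is a smooth solution of \eqref{NS}.

\emph{Step 5: the asymptotics.} By \eqref{wb}, $\|U_1\|_\infty\lesssim\|m'\|_{L^1}+\|\av g\|_\infty\lesssim\delta$. By \eqref{class}, $\|\nabla\phi\|_\infty=o(\delta)$. This proves (i). Statement (ii) follows from \eqref{conv}, $a\to a_*$ and Lemma \ref{phiW}. Since $\omega^W$ vanishes near the critical levels, (iii) is \eqref{lim3} with $\gamma^\pm=\mp\gamma_\pm\cos kx$. \qed

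\section{Appendix}

\noindent\textbf{Proof of Lemma \ref{spec}.}
We treat the singular potential by the quasi-derivative method of \cite{SS}. On $H_0^1(-1,1)$ consider the form
\[
Q_c(\varphi)=\int_{-1}^1(\varphi'^2-2\Sigma_c\varphi\varphi')\,dy .
\]
The second term is bounded by $C\|\Sigma_c\|\,\|\varphi\|^{1/2}\|\varphi'\|^{3/2}$. So the form is closed and bounded below, and its spectrum is discrete. The map $c\mapsto\Sigma_c\in L^2$ is continuous on $[|\beta|,1+\beta^2/4)$. Hence the lowest eigenvalue $E(c)$ is continuous on that interval.

If $\varphi$ is an eigenfunction with eigenvalue $E$, then $\varphi$ and $\varphi^{[1]}=\varphi'-\Sigma_c\varphi$ solve
\[
\varphi'=\Sigma_c\varphi+\varphi^{[1]},\qquad(\varphi^{[1]})'=-\Sigma_c\varphi^{[1]}-(\Sigma_c^2+E)\varphi .
\]
This linear system has integrable coefficients. So every eigenvalue is simple, and $\varphi^{[1]}\ne0$ wherever $\varphi=0$. The function $\varphi\exp(-\int\Sigma_c)$ has the continuous derivative $\varphi^{[1]}\exp(-\int\Sigma_c)$. Therefore $\varphi$ changes sign at each interior zero. Since $Q_c(|\varphi|)=Q_c(\varphi)$, the ground state $\varphi_c$ can be taken nonnegative, and then it is positive. For $c>|\beta|$ the function $\Sigma_c$ is smooth near the walls, so $\varphi_c'(\pm1)\ne0$. Simplicity gives continuous dependence on $c$.

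Let $c>|\beta|$. The positive part of $U_c$ lies in $H_0^1$, and
\[
Q_c((U_c)_+)=\int_{y_-}^{y_+}(U_c'^2+U_c''U_c)\,dy=0 .
\]
This function vanishes near the walls, so it is not a ground state. Hence $E(c)=-k(c)^2<0$.

The substitution $y=\beta/2+\rho t$ gives $E(c)=\rho^{-2}\hat E(\rho)$. Here $\hat E(\rho)<0$ is the lowest Dirichlet eigenvalue of $-\partial_t^2-2\,\mathrm{p.v.}(1-t^2)^{-1}$ on the interval
\[
-(1+\beta/2)/\rho<t<(1-\beta/2)/\rho .
\]
As $c$ increases, $\rho$ decreases to zero and this interval expands, so $\hat E$ does not increase. Thus $k(c)$ is strictly increasing and tends to infinity. Let $k_\beta$ be its limit as $c\downarrow|\beta|$.

Finally let $\beta=c=0$. Then $1-y^2$ is a positive eigenfunction with eigenvalue zero. It is not orthogonal to the ground state, so $E(0)=0$. By continuity, $k_\beta=0$ when $\beta=0$. \qed

\end{document}
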